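\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\providecommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bG}{\mathbf G}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{On covolumes of approximate lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Kazhdan--Margulis theorem, with polynomial bounds, for discrete approximate subgroups of semisimple Lie groups. We also extend Wang's finiteness theorem to approximate lattices in simple Lie groups.
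\end{abstract}

\maketitle

\section{Introduction}

A \textit{$K$-approximate subgroup} of a group $G$ is a symmetric subset $\Lambda$, containing the identity $e$, whose product set $\Lambda^2$ is covered by $K$ left translates of $\Lambda$. When $G$ is a Lie group, $\Lambda$ is \textit{discrete} if $e$ is isolated in $\Lambda^2$. It is an \textit{approximate lattice} if, in addition, $\Lambda\mathcal F=G$ for a set $\mathcal F$ of finite Haar measure. The infimum of the measures of such sets is the \textit{covolume} of $\Lambda$.

Kazhdan and Margulis \cite{KM} proved that the lattices of a semisimple Lie group without compact factors have covolume bounded away from zero. Wang \cite{Wa2} showed that, apart from low-dimensional exceptions, only finitely many conjugacy classes of lattices lie below a given covolume. Approximate lattices go back to Meyer \cite{Mey} in the abelian case. Their non-commutative theory was initiated by Bj\"orklund and Hartnick \cite{BH}, and the definition above is that of Hrushovski \cite{Hr}.

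In this paper, we extend both theorems to approximate lattices. To our knowledge, no lower bound for the covolume was previously available in this setting. The classical proof rests on the Zassenhaus lemma, which says that the elements of a discrete group near the identity generate a nilpotent group. That statement is false for approximate groups, since every finite symmetric set containing $e$ is one.

Throughout, $G$ is a connected semisimple Lie group of dimension $d$, with trivial center and no compact factors, and $K\ge2$. We write $B(r)$ for the exponential image of the open ball of radius $r$ in the Lie algebra, with respect to a canonical metric. The letter $C$ stands for positive constants that depend only on $d$.

\begin{theorem}\label{main}
For every discrete $K$-approximate subgroup $\Lambda$ of $G$, there exists $g\in G$ such that
\[ g\Lambda^2g^{-1}\cap B(K^{-C})=\{e\}. \]
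\end{theorem}

The proof uses a theorem of Breuillard, Green and Tao \cite{BGT} to place the short elements of $\Lambda^2$ in a controlled number of cosets of a nilpotent group. We conjugate along a polynomial curve that expands this group. At any time, each coset then contributes a bounded number of short elements, and a non-divergence estimate yields a time at which none of them is very short.

\begin{corollary}\label{cor1}
The covolume of a $K$-approximate lattice in $G$ is at least $K^{-C}$.
\end{corollary}

Both bounds are of the correct form: Proposition~\ref{sharp} shows that a power of $K$ must be lost. We do not determine the best exponents. The next corollary is the analogue of the Hurwitz bound for the index of one lattice in another.

\begin{corollary}\label{cor2}
Let $\Lambda$ be an approximate lattice in $G$. Every discrete $K$-approximate subgroup containing $\Lambda$ is covered by at most $K^C\covol(\Lambda)$ right translates of $\Lambda^2$.
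\end{corollary}

There is also a consequence for ordinary lattices in products, uniform in the second factor.

\begin{corollary}\label{cor3}
Let $H$ be a locally compact group with Haar measure $\nu$, and let $W$ be a compact $K$-approximate subgroup of $H$. Every lattice in $G\times H$ that projects injectively to $G$ has covolume at least $K^{-C}\nu(W)$.
\end{corollary}

Two approximate subgroups are \textit{commensurable} if each is covered by finitely many left translates of the other. Our finiteness theorem is deduced from the structure theorems of Hrushovski \cite{Hr} and Carolino \cite{Car}.

\begin{theorem}\label{finite}
Let $G$ be simple and let $v>0$. Up to conjugacy and commensurability, there are finitely many $K$-approximate lattices in $G$ of covolume at most $v$. When $G$ is $\PSL(2,\mathbb R)$ or $\PSL(2,\mathbb C)$, those commensurable with a non-arithmetic lattice must be left out of the count.
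\end{theorem}

Section~\ref{al} records two elementary lemmas and describes the arithmetic examples. Section~\ref{lie} constructs the expanding curves. Theorem~\ref{main} and its corollaries are proved in Section~\ref{cov}, and Theorem~\ref{finite} in Section~\ref{fin}. The last section discusses related results and the dependence on $K$.

\section{Approximate Lattices}\label{al}

If $\Lambda$ is a $K$-approximate subgroup, then $\Lambda^j$ is covered by $K^{j-1}$ left translates of $\Lambda$, and $\Lambda^2$ is a $K^2$-approximate subgroup. If $\Lambda$ is discrete, its points are uniformly separated in a left invariant metric. Each $\Lambda^j$ then meets every compact set in a finite set.

\begin{lemma}\label{cover}
Let $A$ and $A'$ be symmetric subsets of a group. Suppose that $E$ is covered by $a$ left translates of $A$, and by $a'$ left translates of $A'$. Then $E$ is a union of at most $aa'$ sets $E_j$ with $E_j^{-1}E_j\subset A^2\cap A'^2$. In particular, $E$ is covered by $aa'$ left translates of $A^2\cap A'^2$ by elements of $E$.
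\end{lemma}

\begin{proof}
Take for the $E_j$ the nonempty sets $E\cap xA\cap yA'$, where $xA$ and $yA'$ run through the given translates. If $z\in E_j$, then $E_j\subset z(A^2\cap A'^2)$.
\end{proof}

Let $\mu$ be a Haar measure on $G$. It is bi-invariant. We say that a measurable set $V$ \textit{packs} with $\Lambda$ if the sets $\lambda V$, $\lambda\in\Lambda$, are pairwise disjoint. This is the case when $\Lambda^2\cap VV^{-1}=\{e\}$.

\begin{lemma}\label{pack}
If $V$ packs with an approximate lattice $\Lambda$, then $\mu(V)\le\covol(\Lambda)$.
\end{lemma}

\begin{proof}
If $\Lambda\mathcal F=G$, then
\[ \mu(V)\le\sum_{\lambda\in\Lambda}\mu(\lambda\mathcal F\cap V)=\sum_{\lambda\in\Lambda}\mu(\mathcal F\cap\lambda^{-1}V)\le\mu(\mathcal F).\qedhere \]
\end{proof}

For the rest of this section, let $G$ be simple. Then $G=\bG(\mathbb F)^\circ$, where $\mathbb F$ is $\mathbb R$ or $\mathbb C$ and $\bG$ is an absolutely simple adjoint group. Suppose that $\bG$ is defined over a number field $k$ that is dense in $\mathbb F$, and put $\Gamma_k=\bG(k)\cap G$. Let $H$ be the product of the non-compact groups $\bG(k_w)$, over the remaining archimedean places $w$. Let $\tau:\Gamma_k\to H$ be the diagonal map.

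For an arithmetic subgroup $\Delta$ of $\Gamma_k$, the graph $\widehat\Delta$ of $\tau|_\Delta$ is an irreducible lattice in $G\times H$, and the closure of $\tau(\Delta)$ contains $H^\circ$ (see e.g. \cite{Mar}). Each compact symmetric neighborhood $W$ of the identity in $H$ defines a \textit{model set}
\[ \Delta(W)=\{\delta\in\Delta:\tau(\delta)\in W\}. \]
By Lemma~\ref{cover}, applied in $G\times H$, its commensurability class is independent of $\Delta$ and $W$. An approximate lattice is \textit{arithmetic} if it is commensurable with such a model set. The case of trivial $H$ accounts for the arithmetic lattices.

\section{The Lie Group $G$}\label{lie}

We identify $G$ with its adjoint image in $\GL(\fg)$. Thus $\exp X=e^{\ad X}$ and $g(\exp X)g^{-1}=\exp(gX)$. Every $X\in\fg$ has a Jordan decomposition $X=X_s+X_n$, with both parts in $\fg$.

\subsection{The Canonical Metric of $G$}

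Let $\theta$ be a Cartan involution of $\fg$. The \textit{canonical metric} is given by
\[ \langle X,Y\rangle=-\operatorname{trace}(\ad X\ad\theta Y). \]
We take $\mu$ to be the corresponding Riemannian measure, and use $\norm{\cdot}$ both for the norm on $\fg$ and for the operator norm. There are finitely many groups $G$ in each dimension, so a constant that depends only on $G$ may be taken to depend only on $d$.

Fix $r_0>0$ so small that $\exp$ is a diffeomorphism on the ball of radius $3r_0$, that $\norm{\ad X}<1$ when $\norm X<r_0$, and that
\begin{equation}\label{tri}
B(r)^2\subset B(3r)\quad\text{for }r\le r_0.
\end{equation}
For such $r$, the measure of $B(r)$ is comparable to $r^d$.

Let $\mathfrak a$ be a maximal abelian subspace of the $(-1)$-eigenspace of $\theta$, and let $\fn$ be the sum of the positive restricted root spaces. Write $\pi$ for the orthogonal projection onto $\fn$. Its kernel $\fq$ is a minimal parabolic subalgebra, and so is its own normalizer. Every element of $G$ has the form $q\sigma$, where $q\fq=\fq$ and $\sigma\in G$ is orthogonal. Since $G$ has no compact factors, each nonzero ideal of $\fg$ meets $\fn$ nontrivially. Hence
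\begin{equation}\label{core}
\bigcap_{g\in G}g^{-1}\fq=0.
\end{equation}

Choose an element of $\mathfrak a$ on which all positive roots are at least $1$, and let $\beta$ be their largest value. Exponentiating its multiples gives elements $a_T\in G$, for $T\ge1$, with
\begin{equation}\label{aT}
\norm{a_T^{-1}}\le T^\beta\quad\text{and}\quad\norm{a_TX}\ge T\norm{\pi X}\text{ for all }X\in\fg.
\end{equation}

\subsection{The Nilpotent Subalgebras of $\fg$}

The nilpotent groups that we shall meet need not be connected. The following lemma deals with this.

\begin{lemma}\label{logs}
Let $N$ be a nilpotent subgroup of $\GL(\fg_{\mathbb C})$. The vectors $X\in\fg$ with $\norm X<r_0$ and $\exp X\in N$ generate a nilpotent subalgebra of $\fg$.
\end{lemma}

\begin{proof}
We use the standard structure of nilpotent linear groups \cite[Chapters 1 and 7]{Weh}. The semisimple parts of the elements of $N$ form a group $N_s$, which is monomial in some basis. The unipotent parts form a group $N_u$, which is unitriangular in some basis. These two groups commute elementwise.

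Let $X$ be as in the statement. Then $\exp X_s\in N_s$ and $\exp X_n\in N_u$. Since $\norm{\ad X}<1$, the eigenvalues of $\exp X_s$ have positive real part. A monomial matrix that is not diagonal has a nonempty collection of eigenvalues with sum zero. Therefore $\exp X_s$ is diagonal.

The exponential function is injective on the spectrum of $\ad X_s$, so $\ad X_s$ is a polynomial in $\exp X_s$. Also, $\ad X_n$ is a polynomial in $\exp X_n-1$ without constant term. It follows that the vectors $X_s$ commute with each other and with all of the $X_n$, and that the operators $\ad X_n$ are simultaneously strictly triangular. The Lie algebra generated by all of these vectors is thus nilpotent.
\end{proof}

The next lemma is a form of the one used by Kazhdan and Margulis \cite{KM}; see also \cite{GLM}. We include a proof.

\begin{lemma}\label{transverse}
There is a constant $0<\kappa\le1$ with the following property. For each nilpotent subalgebra $\fl$ of $\fg$, some orthogonal $\sigma\in G$ satisfies $\norm{\pi\sigma X}\ge\kappa\norm X$ for all $X\in\fl$.
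\end{lemma}

\begin{proof}
The nilpotent subalgebras of a given dimension form a compact subset of a Grassmannian. It is therefore enough to find, for each $\fl$, an orthogonal $\sigma\in G$ with $\fl\cap\sigma^{-1}\fq=0$. By the factorization $g=q\sigma$, any $g\in G$ with $\fl\cap g^{-1}\fq=0$ will do.

Put $\fs=\{X_s:X\in\fl\}$ and $\fu=\{X_n:X\in\fl\}$. On each generalized weight space of $\fl$ in $\fg_{\mathbb C}$, the operator $\ad X_s$ is a scalar that depends linearly on $X$ and vanishes for $X\in[\fl,\fl]$. So $\fs$ is an abelian subalgebra of semisimple elements, and $\fu$ is a subalgebra of nilpotent elements. A self-normalizing subalgebra contains the Jordan parts of its elements. Hence it suffices to show that each of the conditions
\[ \fu\cap g^{-1}\fq=0,\qquad \fs\cap g^{-1}\fq=0 \]
holds on a dense open subset of $G$.

The subalgebra $\fu$ is conjugate into $\fn$ (see e.g. \cite{Mos}). Thus the first condition holds for some $g$, and by analyticity it holds on a dense open set.

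For the second, let $\omega\in\bigwedge^{\dim\fq}\fg$ represent $\fq$. A vector $X$ lies in $g^{-1}\fq$ exactly when $g^{-1}\omega$ is an eigenvector of $X$. Decompose the complexified exterior power into weight spaces of $\fs$. Let $\Omega$ be the set of weights for which the component of $g^{-1}\omega$ does not vanish identically on $G$. On a dense open set, all of these components are nonzero. If $g$ lies in this set and $X\in\fs\cap g^{-1}\fq$, then the weights in $\Omega$ agree on $X$. Consequently $X$ belongs to every conjugate of $\fq$, and $X=0$ by (\ref{core}).
\end{proof}

\subsection{Expanding Curves}

A curve in $G$ is \textit{polynomial} if its matrix entries are polynomials.

\begin{prop}\label{curve}
There are constants $0<c\le1$ and $D\ge1$, depending only on $G$, with the following property. For each nilpotent subalgebra $\fl$ of $\fg$ and each $T\ge1$, there is a polynomial curve $h:[0,1]\to G$, of degree at most $D$, such that
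\begin{align}
\norm{h(t)^{-1}}&\le2T^\beta&&\text{for all }t,\label{ha}\\
\norm{h(t)X}&\ge3cT\norm X&&\text{for all }t\text{ and all }X\in\fl,\label{hb}\\
\max_t\norm{h(t)X}&\ge cT\norm X&&\text{for all }X\in\fg.\label{hc}
\end{align}
\end{prop}

\begin{proof}
By (\ref{core}), there are $g_1,\dots,g_m\in G$ with $\bigcap g_i^{-1}\fq=0$. As $G$ has no compact factors, each $g_i$ is a finite product $\prod_j\exp Y_{ij}$ with $Y_{ij}$ nilpotent. Choose real polynomials $\ell_i$ that equal $1$ at $i$ and vanish at the other points of $\{0,1,\dots,m\}$. Then
\[ p(t)=\prod_i\prod_j\exp(\ell_i(t)Y_{ij}) \]
is a polynomial curve with $p(0)=e$ and $p(i)=g_i$. Let $D$ be its degree.

For $X\ne0$, the polynomial $\pi p(t)X$ is nonzero, so it does not vanish identically on any interval. After rescaling $t$, we may assume that $\norm{p(t)-1}\le\kappa/2$ on $[0,1]$. By compactness of the unit sphere, there is $\kappa'>0$ with
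\[ \max_{0\le t\le1}\norm{\pi p(t)X}\ge\kappa'\norm X\quad\text{for all }X\in\fg. \]

Given $\fl$, take $\sigma$ from Lemma~\ref{transverse} and put $h(t)=a_Tp(t)\sigma$. We have $\norm{p(t)^{-1}}\le2$, and $\norm{\pi p(t)\sigma X}\ge\kappa\norm X/2$ for $X\in\fl$. The three estimates now follow from (\ref{aT}), with $c=\min\{\kappa/6,\kappa'\}$.
\end{proof}

\section{The Covolume of Approximate Lattices}\label{cov}

Two further ingredients enter the proof of Theorem~\ref{main}. A structure theorem for finite approximate groups takes the place of the Zassenhaus lemma. An inequality of Remez limits the time for which an element can be very short.

\subsection{Breuillard, Green and Tao's Result}

The following is the characteristic zero structure theorem of \cite{BGT}. The nilpotent group is not required to be discrete.

\begin{theorem}[Breuillard--Green--Tao]\label{bgt}
Every finite $K$-approximate subgroup of $\GL(d,\mathbb C)$ is covered by at most $K^C$ left cosets of a nilpotent subgroup.
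\end{theorem}

\begin{prop}\label{pieces}
There is a constant $C_1=C_1(d)\ge1$ with the following property. Let $\Lambda$ be a discrete $K$-approximate subgroup of $G$, and let $A=\Lambda^2\cap B(r_0)$. Then there is a nilpotent group $N<\GL(\fg_{\mathbb C})$ such that $A$ is a union of at most $K^{C_1}$ sets $A_j$ with
\[ A_j^{-1}A_j\subset\Lambda^2\cap N. \]
\end{prop}

\begin{proof}
The set $A$ is finite and symmetric, and $A^2\subset\Lambda^4\cap B(3r_0)$. The ball $B(3r_0)$ is covered by $m$ left translates of $B(r_0/3)$, where $m$ depends only on $G$. By Lemma~\ref{cover} and (\ref{tri}), $A$ is an $mK^3$-approximate subgroup. Theorem~\ref{bgt} covers $A$ by $K^C$ left cosets of a nilpotent group $N$. Since $A$ is also covered by $K$ left translates of $\Lambda$, a second application of Lemma~\ref{cover} gives the result.
\end{proof}

It is important that the quotients lie in $\Lambda^2$, and not merely in $\Lambda^4$. This is what allows the argument below to be repeated without loss.

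\subsection{Remez's Result}

We write $|E|$ for the Lebesgue measure of a set of real numbers. For the next inequality, see \cite[Section 5.1]{BE}.

\begin{theorem}[Remez]\label{remez}
Let $P$ be a real polynomial of degree at most $n$, let $I$ be a bounded interval, and let $E\subset I$ have positive measure. Then
\[ \sup_I|P|\le\left(\frac{4|I|}{|E|}\right)^n\sup_E|P|. \]
\end{theorem}

\begin{corollary}\label{sublevel}
Let $f\ge0$ be a function on $[0,1]$ whose square is a polynomial of degree at most $2D$. If $0<\varepsilon\le\delta\le\max f$, then
\[ |\{f<\varepsilon\}|\le4(\varepsilon/\delta)^{1/D}\,|\{f<\delta\}|. \]
\end{corollary}

\begin{proof}
The set $\{f<\delta\}$ is not all of $[0,1]$, so the supremum of $f$ on each of its components $I$ is $\delta$. Apply Theorem~\ref{remez} to $f^2$ and $E=I\cap\{f<\varepsilon\}$, and sum over $I$.
\end{proof}

We shall sum this estimate over families of disjoint sublevel sets. That device comes from the non-divergence theory of unipotent flows; see Kleinbock and Margulis \cite{KlM}.

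\subsection{Main Result}

We recall the statement to be proved.

\medskip
\noindent{\bf Theorem \ref{main}}\quad{\sl For every discrete $K$-approximate subgroup $\Lambda$ of $G$, there exists $g\in G$ such that $g\Lambda^2g^{-1}\cap B(K^{-C})=\{e\}$.}

\begin{proof}
Let $r(\Lambda)$ be the largest $r\le r_0$ with $\Lambda^2\cap B(r)=\{e\}$. It is positive because $\Lambda$ is discrete. With the constants of Propositions~\ref{curve} and \ref{pieces}, put
\[ M=K^{C_1},\qquad T=\frac2c(8M)^D,\qquad r_*=\frac{r_0}{6cT^{\beta+1}}. \]
Then $r_*\ge K^{-C}$. We claim that if $r(\Lambda)\le r_*$, then some conjugate $\Lambda'$ of $\Lambda$ has $r(\Lambda')\ge2r(\Lambda)$. Conjugation does not change $K$, so finitely many applications of the claim prove the theorem.

Write $r=r(\Lambda)$ and $\delta=cTr$. Our choices give
\begin{equation}\label{choice}
2r\le\delta,\qquad6T^\beta\delta\le r_0,\qquad4(2r/\delta)^{1/D}=\frac1{2M}.
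\end{equation}
Let $A$, $A_j$ and $N$ be as in Proposition~\ref{pieces}. Let $\fl$ be the nilpotent subalgebra that Lemma~\ref{logs} associates to $N$, and let $h$ be the curve that Proposition~\ref{curve} associates to $\fl$ and $T$.

Each $\gamma\in A\setminus\{e\}$ can be written uniquely as $\exp X_\gamma$, with $r\le\norm{X_\gamma}<r_0$. Define
\[ I_\gamma=\{t\in[0,1]:\norm{h(t)X_\gamma}<\delta\},\qquad J_\gamma=\{t\in[0,1]:\norm{h(t)X_\gamma}<2r\}. \]
By (\ref{hc}), the maximum of $\norm{h(t)X_\gamma}$ is at least $\delta$. Corollary~\ref{sublevel} and (\ref{choice}) therefore give
\begin{equation}\label{JI}
|J_\gamma|\le\frac{|I_\gamma|}{2M}.
\end{equation}

Next we show that $I_\gamma$ and $I_{\gamma'}$ are disjoint when $\gamma$ and $\gamma'$ are distinct nontrivial elements of the same $A_j$. Suppose that $t$ lies in both, and let $\eta=\gamma^{-1}\gamma'$. By (\ref{tri}),
\[ h(t)\eta h(t)^{-1}=\exp Y\quad\text{with}\quad\norm Y<3\delta. \]
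Hence $\eta=\exp Z$, where $Z=h(t)^{-1}Y$. By (\ref{ha}) and (\ref{choice}), $\norm Z<r_0$. Since $\eta\in N$, we have $Z\in\fl$. Since $\eta$ is a nontrivial element of $\Lambda^2$, we have $\norm Z\ge r$. Now (\ref{hb}) gives $\norm Y\ge3cTr=3\delta$, a contradiction.

There are at most $M$ sets $A_j$, so $\sum_\gamma|I_\gamma|\le M$. By (\ref{JI}), $\sum_\gamma|J_\gamma|\le1/2$. We may thus choose $t\in[0,1]$ that lies in no $J_\gamma$. Put $\Lambda'=h(t)\Lambda h(t)^{-1}$.

Suppose that $\gamma\in\Lambda^2\setminus\{e\}$ and $h(t)\gamma h(t)^{-1}=\exp Y$, with $\norm Y<2r$. The vector $X=h(t)^{-1}Y$ satisfies $\norm X<4T^\beta r\le r_0$. Thus $\gamma\in A$ and $X=X_\gamma$, which puts $t$ in $J_\gamma$. This is impossible, so $r(\Lambda')\ge2r$.
\end{proof}

With $g$ as in the theorem, we may assume $K^{-C}\le r_0$ and set $V=g^{-1}B(K^{-C}/3)g$. After increasing $C$, we obtain for every discrete $K$-approximate subgroup $\Lambda$ an open set $V$ with
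\begin{equation}\label{V}
\Lambda^2\cap VV^{-1}=\{e\}\quad\text{and}\quad\mu(V)\ge K^{-C}.
\end{equation}
Corollary~\ref{cor1} follows from (\ref{V}) and Lemma~\ref{pack}.

\begin{proof}[Proof of Corollary~\ref{cor2}]
Let $\Sigma\supset\Lambda$ be a discrete $K$-approximate subgroup. Applying (\ref{V}) to $\Sigma^2$, we find $V$ with $\Sigma^4\cap VV^{-1}=\{e\}$ and $\mu(V)\ge K^{-C}$. Suppose that $x_1,\dots,x_m\in\Sigma$ and that the sets $\Lambda x_i$ are disjoint. Then the sets $\lambda x_iV$ are all disjoint. By Lemma~\ref{pack}, applied to $\bigcup x_iV$, we have $m\mu(V)\le\covol(\Lambda)$. When $m$ is maximal, $\Sigma\subset\bigcup\Lambda^2x_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor3}]
Let $\Delta$ be the lattice, and let $\Lambda$ be the projection to $G$ of $\Delta\cap(G\times W^2)$. By Lemma~\ref{cover}, $\Lambda$ is a $K^3$-approximate subgroup. It is discrete because $W^4$ is compact. Take $V$ as in (\ref{V}). An element of $\Delta\cap(VV^{-1}\times W^2)$ projects to $e$, and so is trivial. Hence $V\times W$ injects into $\Delta\backslash(G\times H)$.
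\end{proof}

\section{Finiteness}\label{fin}

In this section $G$ is simple. We show that an arithmetic approximate lattice of bounded covolume arises from a lattice of bounded covolume in one of finitely many groups $G\times H$.

\subsection{Hrushovski's Result}

The following classification is proved in \cite[Section 7]{Hr}. A higher rank version is due to Machado \cite{Mac}.

\begin{theorem}[Hrushovski]\label{hru}
An approximate lattice in $G$ is arithmetic or is commensurable with a lattice.
\end{theorem}

This theorem does not bound the field $k$, nor the number of translates involved in the commensurability. The next lemma lets us work inside $\Gamma_k$.

\begin{lemma}\label{rational}
If an approximate lattice $\Lambda$ is commensurable with a model set $\Delta(W)\subset\Gamma_k$, then $\Lambda\subset\Gamma_k$.
\end{lemma}

\begin{proof}
By Lemma~\ref{cover}, there is a smallest connected algebraic subgroup $\mathbf L$ of $\bG$ such that finitely many cosets of $\mathbf L$ cover $\Lambda$. Conjugation by the Zariski dense group $\Gamma_k$ preserves the commensurability class of $\Delta(W)$, so $\mathbf L$ is normal. As $\Lambda$ is infinite, $\mathbf L=\bG$.

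Let $\lambda\in\Lambda$. Since $\Lambda\subset\lambda^{-1}\Lambda^3\lambda$, finitely many cosets of $\lambda^{-1}\Gamma_k\lambda$ cover $\Lambda$. By Lemma~\ref{cover}, the same is true of $\Gamma_k\cap\lambda^{-1}\Gamma_k\lambda$, and so this group is Zariski dense. Conjugation by $\lambda$ thus carries a Zariski dense set of $k$-points to $k$-points, and is defined over $k$. Because $\bG$ is adjoint, $\lambda\in\bG(k)$.
\end{proof}

\subsection{Carolino's Result}

We use the Gleason--Yamabe theorem for approximate groups, proved in \cite{Car}.

\begin{theorem}[Carolino]\label{car}
For each $K$ there is a number $m(K)$ with the following property. Let $A$ be an open, relatively compact $K$-approximate subgroup of a locally compact group. Then there are an open subgroup $L$ and a compact normal subgroup $L_0$ of $L$ such that $A$ is covered by $m(K)$ left cosets of $L$, and $L/L_0$ is a Lie group of dimension at most $m(K)$.
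\end{theorem}

The conclusion also holds for a compact $K$-approximate subgroup $W$ with nonempty interior. Indeed, $W^2$ contains an open symmetric neighborhood $U$ of $e$. The open set $UWU$ lies between $W$ and $W^5$, so it is a $K^9$-approximate subgroup.

\subsection{Proof of Theorem~\ref{finite}}

We rely on two classical results. The first is that a connected adjoint semisimple group without compact factors has finitely many conjugacy classes of irreducible lattices of bounded covolume. This is due to Wang \cite{Wa2} when no factor is $\PSL(2,\mathbb R)$ or $\PSL(2,\mathbb C)$. For products of these two groups it holds for arithmetic lattices, by Borel \cite{Bor}. The second is the Kunze--Stein inequality, proved in general by Cowling \cite{Cow}. On a semisimple Lie group with finite center and finitely many components,
\begin{equation}\label{KS}
\norm{f_1*f_2}_2\le b\,\norm{f_1}_{4/3}\norm{f_2}_2,
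\end{equation}
where $b$ depends only on the group and its Haar measure.

\begin{proof}
Let $\Lambda$ be a $K$-approximate lattice of covolume at most $v$. Suppose first that $\Lambda$ is commensurable with a non-arithmetic lattice $\Gamma$. Conjugation by an element of $\Lambda$ preserves the commensurability class of $\Lambda$, so $\Lambda$ lies in the commensurator of $\Gamma$. By Margulis' criterion \cite[Chapter IX]{Mar}, this commensurator is a lattice. Its covolume is at most $v$, and Wang's theorem applies.

By Theorem~\ref{hru} and Lemma~\ref{rational}, we may now assume that $\Lambda\subset\Gamma_k$ and that $\Lambda$ is commensurable with the model sets in $\Gamma_k$.

\smallskip
\textit{Step 1. The finite places.} Let $P$ be the closure of $\Gamma_k$ in the group of finite adelic points of $\bG$, and let $\iota:\Gamma_k\to P$ be the inclusion. The group $P$ is totally disconnected, and the preimage of each compact open subgroup is arithmetic. The closure $W_P$ of $\iota(\Lambda)$ is a compact $K$-approximate subgroup.

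We check that $W_P$ has nonempty interior. Fix a compact open subgroup $U_0$ of $P$, and put $\Delta_0=\iota^{-1}(U_0)\cap\tau^{-1}(H^\circ)$. The closure of $\iota(\Delta_0)$ has finite index in $U_0$, so it is open. For every open subgroup $U$ of $U_0$, the group $\tau(\Delta_0\cap\iota^{-1}U)$ is dense in $H^\circ$. A model set $\Delta_0(W)$ therefore meets every coset of $\Delta_0\cap\iota^{-1}U$ in $\Delta_0$, and its image is dense in $\iota(\Delta_0)$. Thus finitely many translates of $W_P$ cover a nonempty open set, as required.

Apply Theorem~\ref{car} to $W_P$. The Lie group $L/L_0$ is totally disconnected, so $L_0$ is open and $\iota^{-1}(L_0)$ is arithmetic. It is normalized by $\Delta=\iota^{-1}(L)$. By the Borel density theorem, a lattice in $G\times H$ has finite index in its normalizer. Hence $\Delta$ is arithmetic as well.

The set $\Lambda$ is covered by $m$ cosets of $\Delta$, where $m$ depends only on $K$. Put $\Lambda_1=\Lambda^2\cap\Delta$. By Lemma~\ref{cover}, $\Lambda_1$ is a $K^3$-approximate subgroup, and $\Lambda\subset Y\Lambda_1$ for a set $Y$ of at most $m$ elements. Taking inverses gives $\Lambda\subset\Lambda_1Y^{-1}$. Consequently there is a set $\mathcal F$ with
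\begin{equation}\label{F}
\Lambda_1\mathcal F=G\quad\text{and}\quad\mu(\mathcal F)\le2mv.
\end{equation}

\smallskip
\textit{Step 2. The infinite places.} Let $H_1$ and $W_1$ be the closures of $\tau(\Delta)$ and $\tau(\Lambda_1)$. Then $H^\circ\subset H_1\subset H$, and $W_1$ is a compact $K^3$-approximate subgroup of $H_1$. It has nonempty interior, because $\Lambda_1$ is commensurable with a model set $\Delta(W)$.

An open subgroup of $H_1$ contains $H^\circ$, so its compact normal subgroups are finite. Theorem~\ref{car} therefore bounds $\dim H$ in terms of $K$. This leaves finitely many possibilities for the Lie group $H_1$. Fix a Haar measure $\nu$ on each, and a constant $b$ for which (\ref{KS}) holds on all of them.

The convolution of the characteristic functions of $W_1$ and $W_1^2$ equals $\nu(W_1)$ on $W_1$. Since $\nu(W_1^2)\le K^3\nu(W_1)$, the inequality (\ref{KS}) yields
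\[ \nu(W_1)^{3/2}\le b\,\nu(W_1)^{3/4}\left(K^3\nu(W_1)\right)^{1/2}. \]
Hence $\nu(W_1)\le b^4K^6$ and $\nu(W_1^2)\le b^4K^9$.

\smallskip
\textit{Step 3. The lattice.} Let $(x,y)\in G\times H_1$. As $W_1$ has nonempty interior, some $\delta\in\Delta$ satisfies $\tau(\delta)y\in W_1$. By (\ref{F}), $\delta x\in\lambda\mathcal F$ for some $\lambda\in\Lambda_1$. The element $\lambda^{-1}\delta$ then carries $(x,y)$ into $\mathcal F\times W_1^2$. So the covolume of $\widehat\Delta$ in $G\times H_1$ is at most $2mb^4K^9v$.

The irreducible arithmetic lattice $\widehat\Delta\cap(G\times H^\circ)$ has the same covolume in $G\times H^\circ$. The factors of this group all have the same absolute type. By the theorems of Wang and Borel, the lattice lies in one of finitely many conjugacy classes. Conjugate lattices have conjugate model sets, and $\Lambda$ is commensurable with a model set of this lattice. The theorem follows.
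\end{proof}

\section{Covolume Bounds}

We close by placing these results among the known ones.

\subsection{Lattices}

Wang \cite{Wa1} computed an explicit radius for the Kazhdan--Margulis theorem, with respect to the canonical metric. Gelander, Levit and Margulis \cite{GLM} proved an effective version, which bounds the proportion of conjugates of a lattice that meet a small ball nontrivially. Both arguments depend on the Zassenhaus lemma. For subgroups, Theorem~\ref{main} recovers the original statement of \cite{KM}, without a numerical radius.

\subsection{Approximate Lattices}

The work of Bj\"orklund and Hartnick \cite{BH}, Machado \cite{Mac} and Hrushovski \cite{Hr} describes approximate lattices mainly up to commensurability. That relation preserves neither $K$ nor the covolume. The proof of Theorem~\ref{main} makes no use of the classification, and it applies equally to discrete approximate subgroups of infinite covolume.

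\subsection{The Dependence on $K$}

Unions of double cosets show that polynomial decay does occur.

\begin{prop}\label{sharp}
There is a constant $c_0$, depending only on $G$, with the following property. For infinitely many $K$, there is a $K$-approximate lattice $\Lambda$ such that every conjugate of $\Lambda^2$ has a nontrivial element in $B(c_0K^{-1/d})$. Moreover, the $K^2$-approximate lattice $\Lambda^2$ has covolume at most $c_0/K$.
\end{prop}

\begin{proof}
Let $\Gamma$ be an arithmetic lattice in $G$, and let $S$ be a finite symmetric subset of its commensurator with $e\in S$. The set $\Lambda=\Gamma S\Gamma$ is a disjoint union of finitely many cosets $x_1\Gamma,\dots,x_K\Gamma$. The number $K$ can be made arbitrarily large, since $\Gamma$ has infinite index in its commensurator. We have $\Lambda^2=\bigcup x_i\Lambda$, so $\Lambda$ is a $K$-approximate lattice.

By symmetry, $\Lambda$ is also the disjoint union of the cosets $\Gamma x_i^{-1}$. If $V$ packs with $\Lambda$, then the sets $x_i^{-1}V$ are disjoint and their union packs with $\Gamma$. Hence
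\begin{equation}\label{upper}
\mu(V)\le\covol(\Gamma)/K.
\end{equation}
If $g\Lambda^2g^{-1}\cap B(r)=\{e\}$ with $r\le r_0$, we may take $V=g^{-1}B(r/3)g$. This proves the first assertion.

For the second, cover $G$ by open sets $U_1,U_2,\dots$ that pack with $\Lambda$. Define inductively
\[ V_j=U_j\setminus\Lambda^2(V_1\cup\dots\cup V_{j-1}). \]
The union $V$ of these sets packs with $\Lambda$ and satisfies $\Lambda^2V=G$. Now apply (\ref{upper}).
\end{proof}

\end{document}
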